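\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,latexsym,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{remark}{{\it Remark}}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\dd}{{\rm d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cK}{{\cal K}}
\newcommand{\cM}{{\cal M}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cT}{{\cal T}}
\newcommand{\cY}{{\cal Y}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Hess}{{\rm Hess}}
\newcommand{\nn}[1]{\vert\!\vert\!\vert #1\vert\!\vert\!\vert}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\done}{$\Diamond$\vspace{0.1in}}

\begin{document}

\title{The Atiyah--Jones conjecture for instantons over asymptotically locally flat gravitational instantons}
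\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the global topology of the framed moduli spaces of SU$(2)$ instantons over an arbitrary asymptotically locally flat (ALF) gravitational instanton, cyclic or dihedral, with any non-central holonomy at infinity and any magnetic charge.

We prove the Atiyah--Jones conjecture for these spaces. The inclusion of the moduli space into the space of all framed connections is a homotopy equivalence through dimension $k-c$, where $k$ is an effective instanton number and $c$ depends only on the four-manifold.

The proof is Morse theoretic. It rests on two facts: the Coulomb energy of the charge density is superharmonic along quaternionic lines of deformations, and only one of the two kinds of constituent monopoles can be driven to infinity.

As applications we treat calorons, the multi-Taub--NUT spaces and the dihedral spaces.
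\end{abstract}

\centerline{\small AMS Classification: Primary: 58D27; Secondary: 53C07, 53C26, 58E15}

\section{Introduction}

A {\it gravitational instanton} is a complete hyper-K\"ahler four-manifold with decaying curvature. Those of cubic volume growth are called ALF. Far out they are circle bundles over $\R^3$ or $\R^3/\pm1$ with fibres of bounded length. They form two families \cite{min,che-che}. The {\it cyclic} family consists of $\R^3\times S^1$ and the multi-Taub--NUT spaces. The {\it dihedral} family consists of the Atiyah--Hitchin manifold and the other $D_n$ spaces.

Etesi and Jardim \cite{ete-jar} introduced framed moduli spaces of rapidly decaying SU$(2)$ instantons over ALF spaces and studied their energy and dimension. They left open even whether these spaces are non-empty at high energy. Since then Cherkis \cite{che} has introduced the bow construction. Cherkis, Larra\'in-Hubach and Stern \cite{cls} have shown that a finite energy instanton with generic holonomy has quadratic curvature decay, and have determined its asymptotics over multi-Taub--NUT spaces. The bow varieties of the cyclic case are studied in \cite{nak-tak}, and calorons are described by holomorphic data in \cite{cha-hur}.

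The basic global question about an instanton moduli space is the one raised by Atiyah and Jones \cite{ati-jon}: as the charge grows, does it approximate the homotopy type of the space of {\it all} connections? For closed four-manifolds Taubes \cite{tau4} proved this in the limit of infinite charge. The conjecture itself was proved for $S^4$ by Boyer, Hurtubise, Mann and Milgram \cite{bhmm}, for ruled surfaces in \cite{hur-mil} and for rational surfaces in \cite{gas}; see \cite{bgr} for a survey. These proofs use holomorphic descriptions of the moduli space, as does Segal's theorem on rational maps \cite{seg}, which is the analogue for monopoles. We know of no such theorem over a non-flat ALF space.

Here we prove the conjecture over every ALF gravitational instanton $M$, for non-central holonomy at infinity. Let $\cM$ be a framed moduli space and $\cB$ the corresponding space of all framed connections. Theorem \ref{main} states that
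\[\pi_i(\cM)\cong\pi_i(\cB),\qquad H_i(\cM;\Z)\cong H_i(\cB;\Z)\qquad\mbox{for }i<k-c(M).\]
The number $k$ is defined by indices of Dirac operators. For fixed asymptotics it equals the energy plus a constant. For calorons it is the smaller of the two numbers of constituent monopoles. No symmetry of $M$ and no holomorphic or bow description is used.

In Section \ref{s2} we set up the configuration space and prove two estimates for zero modes.

In Section \ref{s3} we add small penalty terms to the Yang--Mills functional and show that its critical points at a definite height above the minimum have Morse index at least $k-c$ (Theorem \ref{index}). Averaging the Hessian over the quaternionic structure is an idea of Taubes \cite{tau2}, who also developed min-max theory for monopoles \cite{tau3}. The difficulty is that instantons can bubble and monopoles can escape. We show that each bubble or escaping cluster takes away only its four translation modes. We also show that all escaping clusters have the same magnetic type, so that there are not too many of them.

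In Section \ref{s4} we deduce the main theorem. The energy restriction in Theorem \ref{index} is removed by creating instanton--anti-instanton pairs and annihilating them one at a time.

Section \ref{s5} contains examples. Section \ref{s6} is an Appendix with a deformation lemma and a retraction lemma.

Central holonomy, larger gauge groups and non-hyper-K\"ahler metrics such as the Riemannian Schwarzschild space are not treated.

\section{The configuration space}\label{s2}

Let $(M,\omega_1,\omega_2,\omega_3)$ be a connected, complete hyper-K\"ahler four-manifold, oriented so that the $\omega_j$ are self-dual. An {\it instanton} is a connection with $F^+=0$. We call $M$ {\it ALF} if the complement of a compact set has a covering $\Omega$ of degree one or two of the following kind. The space $\Omega$ is a circle bundle over the exterior of a ball in $\R^3$, with a connection form $\theta$ of period $2\pi$, and
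\[\omega_j=\dd x_j\wedge\theta+V\dd x_k\wedge\dd x_l+O(|x|^{-3}),\qquad V=1+\frac{\rm const}{|x|},\qquad\dd\theta=*\dd V.\]
Here $(jkl)$ is cyclic and the error bound holds for all derivatives. In degree two the deck transformation reverses $x$ and $\theta$. Up to scale this covers both families \cite{min,che-che}.

Fix a smooth function $r\geq1$ which equals $|x|$ far out and equals $1$ near a point $o$. A {\it cell} $Q$ is the part of $\Omega$ over a unit lattice cube; the rest of $M$ counts as one more cell. We write $B(x)$ for the unit ball about $x$, and $d$ for distance.

Let $\Delta=\dd^*\dd$, $G_0=\Delta^{-1}$, $G_1=(1+\Delta)^{-1}$ and $\cK=G_0-G_1=G_0G_1$. Their kernels are positive. The Li--Yau estimates \cite{li-yau} and the local parametrix give
\[G_0\asymp d^{-2}+d^{-1},\qquad G_1\leq Cd^{-2}e^{-d/2},\qquad|\nabla\cK|\leq C\min(d^{-1},d^{-2}).\]
For bounded $d$ we have $G_1\asymp d^{-2}$ and $\cK=\frac1{8\pi^2}\log\frac1d+O(1)$. Put $[\varphi]:=\sup G_0|\varphi|$. By Kato's inequality, the Hardy and Sobolev inequalities of $M$ give
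\begin{equation}\label{sob}
\|s/r\|_2+\Big(\sum_Q\|s\|^6_{L^4(Q)}\Big)^{1/6}\leq C\|\nabla_As\|_2
\end{equation}
for compactly supported sections $s$ and any unitary connection $A$. Let $\dot H^1$ be the completion in the norm on the right.

Let $E$ be an SU$(2)$ bundle over $M$, with the inner product $-\frac1{8\pi^2}{\rm tr}(\xi\eta)$ on ${\rm ad}E$. The {\it charge density} is $e=|F^-|^2-|F^+|^2$. Over $\Omega$ let $W$ denote the holonomy around the circle fibres. It is parallel along the fibres, and $|\nabla_AW|\leq C\oint|F|$.

\begin{definition}
A {\rm model connection} is a smooth connection $A_0$ on $E$ such that $F=O(r^{-2})$, $F^+=O(r^{-3})$ and ${\rm tr}\,W\to2\cos2\pi\mu$ at infinity, where $0<\mu<\frac12$.
\end{definition}

\noindent By \cite[Theorem A]{cls}, a finite energy instanton with generic holonomy is itself a model connection. Let $\cT$ be the Banach space of ${\rm ad}E$-valued 1-forms $a$ with $a\in L^2$, $r\nabla_{A_0}a\in L^2$ and $\nabla_{A_0}a\in L^6$. Compactly supported smooth forms are dense in $\cT$. By (\ref{sob}), $\|r^{1/2}a\|_4+\|a\|_\infty\leq C\|a\|_\cT$. Put
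\[\cA:=A_0+\cT,\qquad\cN:=\{A\in\cA:F^+_A=0\}.\]
The charge $\int e$ is constant on $\cA$. For $A\in\cA$ the Sobolev inequality on the exterior of a ball in $\R^3$ gives $\|{\rm tr}\,W-2\cos2\pi\mu\|_6\leq C\|F\|_2$.

\begin{lemma}\label{comp}
Let $A_n$ be connections with $\|F\|_2+\|F^+\|_6$ bounded, over smoothly converging pointed manifolds. After gauge transformations, a subsequence converges weakly in $L^6_1$ on compact subsets of the complement of a finite set. If $F^+_{A_n}\to0$ in $L^2_{loc}$, then the limit extends to a smooth instanton, and the curvatures converge in $L^2_{loc}$ off the finite set.
\end{lemma}

\pf On a ball of small energy, Uhlenbeck's Coulomb gauge and the equation $(\dd^*+\dd^+)A=F^+-(A\wedge A)^+$ bound $A$ in $L^6_1$ on a smaller ball. Now apply her weak compactness and removable singularity theorems \cite{uhl}. The local Chern--Simons formula shows that $e$ converges as a distribution, which gives the last claim. \done

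Let $I_0=1$, and let $I_1,I_2,I_3$ be the complex structures acting on 1-forms. The deformation operator $\dd_A^*\oplus\dd_A^+$ can be written as $D_Aa=(\dd^*_AI_ja)_{j=0}^3$. Hence
\[K_A:=\{a\in L^2:D_Aa=0\}\]
is invariant under the $I_j$. The Weitzenb\"ock formulas read
\begin{equation}\label{weitz}
D_A^*D_A=\nabla^*\nabla+F^-\cdot\ ,\qquad D_AD_A^*=\nabla^*\nabla+F^+\cdot\ ,\qquad2\dd_A^+\dd_A^*=\nabla^*\nabla+F^+\cdot\ .
\end{equation}
The last one holds on self-dual forms. Moreover $\la F^-\cdot a,a\ra$ is a constant multiple of $\la F^-,[a\wedge a]\ra$.

Far out, a connection is abelian on all but boundedly many cells. The next lemma makes this precise.

\begin{lemma}\label{abel}
Suppose $\|F\|_2+\|F^+\|_6+\|{\rm tr}\,W-2\cos2\pi\mu\|_6\leq C_0$. Then there are a section $\sigma$ of ${\rm ad}E$ over $\Omega$, with $|\sigma|$ bounded, and numbers $h_Q\geq r_Q^{-2}$, such that:
\begin{itemize}
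\item[(i)] $\|F\|_{L^2(Q)}+\|\nabla_A\sigma\|_{L^2(Q)}\leq h_Q$ and $\sum h_Q^2\leq C$;
\item[(ii)] near each cell meeting the support of $\sigma$, the connection is bounded in $L^6_1$ modulo gauge;
\item[(iii)] on all but $C$ cells, $\sigma$ is the positive multiple of $W-W^{-1}$ with $\sigma^2=-1$.
\end{itemize}
If in addition $F$ is bounded in $L^6$ on unit balls, then
\begin{equation}\label{zero}
\|a\|_2\leq C\|\nabla_Aa\|_2\qquad\mbox{for all }a\in K_A.
\end{equation}
The constant $C$ depends only on $M$, $\mu$ and $C_0$.
\end{lemma}

\pf Fix a small $\eta>0$. Call a cell {\it bad} if it lies in $\{r\leq1/\eta\}$, or if on its fivefold enlargement either the energy exceeds $\eta$ or $|{\rm tr}\,W-2\cos2\pi\mu|$ exceeds $\eta$ somewhere. Where the energy is small, $F$ is bounded in $L^6$, so ${\rm tr}\,W$ is uniformly H\"older continuous. Thus there are boundedly many bad cells. Define $\sigma$ as in (iii), multiplied by a cut-off function which vanishes on the bad cells and equals $1$ away from their neighbours. Then (i)--(iii) follow from $|\nabla W|\leq C\oint|F|$.

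Let $a\in K_A$. By local elliptic estimates $a\in L^2_1$. On the bad cells and their neighbours, (\ref{sob}) bounds $a$ by $\|\nabla a\|_2$. On any other cell let $\alpha_Q\in\R^4$ be the integral of $\la a,\sigma\ra$, in the coframe $(\theta,\dd x_j)$, against a fixed bump function $\phi_Q$ on the cube. A parallel form on such a cell commutes with $W$, so it is determined by $\alpha_Q$. By compactness, if $\eta$ is small,
\[\|a\|_{L^2(Q)}\leq C\big(\|\nabla a\|_{L^2(Q)}+|\alpha_Q|\big).\]

On functions $z:\R^3\to\R^4$, the untwisted operator $D^*$ equals the flat Dirac operator up to an error $O(|\nabla z|/r)$. Solve the flat equation with right hand side $\sum\alpha_Q\phi_Q$. The solution satisfies $\|\nabla z\|_2+\|(\sup_Q|z|)\|_{\ell^6}\leq C\|\alpha\|_{\ell^2}$. The identity $\la a,D_A^*(\sigma z)\ra=0$ gives
\[\|\alpha\|^2_{\ell^2}\leq C\|\alpha\|_{\ell^2}\Big(\|a/r\|_2+\|h\|_{\ell^2}\big\|(\|a\|_{L^2(Q)})\big\|_{\ell^3}\Big).\]
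By (\ref{sob}) and interpolation, the $\ell^3$ norm is at most $C\|a\|_2^{1/2}\|\nabla a\|_2^{1/2}$. Hence $\|a\|_2\leq C\|\nabla a\|_2+C\|a\|_2^{1/2}\|\nabla a\|_2^{1/2}$, which proves (\ref{zero}). \done

We shall count monopoles of the two types by harmonic spinors. Give $M$ the spin structure for which $S^+$ is trivial. Let $T_+$ be the trivial flat bundle of rank four. Let $T_-$ be a rank four unitary bundle whose connection over $\Omega$ is the sum of two copies of ${\rm diag}({\bf i},-{\bf i})\,\theta/2V$. In the dihedral case the deck transformation swaps the two entries. This bundle is topologically trivial on the end, so it extends over $M$. Its curvature satisfies $F^+=O(r^{-5})$, and its fibre holonomy tends to $-1$. Let $\partial^\pm_A$ be the Dirac operator on $S^-\otimes E\otimes T_\pm$.

Regard $D_A$ and $\partial_A^\pm$ as operators $L^2\to(\dot H^1)^*$. Let $A\in\cA$. By (\ref{sob}), the form $\int|F^+||s|^2$ is compact on $\dot H^1$. So by (\ref{weitz}) the adjoint operators have closed range and finite dimensional kernel. The kernel of $D_A$ is finite dimensional by (\ref{zero}) and (\ref{weitz}). The kernel of $\partial_A^\pm$ is finite dimensional because the fibre holonomy of $E\otimes T_\pm$ stays away from $1$ at infinity. Multiplication by an element of $\cT$ is compact from $\dot H^1$ to $L^2$, so the indices are constant on $\cA$.

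\begin{definition}
Put $N=\frac14{\rm ind}_\R D_A$ and $n_\pm=\frac14{\rm ind}_{\mathbb C}\,\partial_A^\pm$. The {\rm effective charge} of $A_0$ is
\[k:=N-\max(n_+,n_-).\]
\end{definition}

\noindent Grafting a unit instanton into $A_0$ near $o$ raises $N$ by $2$ and $n_\pm$ by $1$, by excision \cite{gro-law}, \cite[\S7.1]{don-kro}. So it raises both $k$ and the charge by $1$.

Let $\|y\|_*=(\sum_Q\|y\|_{L^{4/3}(Q)}^{6/5})^{5/6}$. From now on $c(L)$ denotes a constant depending only on $M$ and $L$.

\begin{lemma}\label{count}
There is an $\eta_0>0$, depending only on $M$, with the following property. Let $A\in\cA$ satisfy $\int r^{3/2}|F^+|^2\leq L$. Then a space of compactly supported spinors, on whose non-zero elements $\|\partial_A^\pm s\|_*<\eta_0\|s\|_2$, has complex dimension at most $4n_\pm+c(L)$.
\end{lemma}

\pf By (\ref{sob}) we can choose $\eta_0$ so that $\partial_A^\pm:L^2\to(\dot H^1)^*$ has norm less than $\frac12$ on such a space. Compare the singular values of this operator with those of its adjoint. The dimension is at most $4n_\pm$ plus the maximal dimension $l$ of a subspace of $\dot H^1$ on which $\|\nabla s\|_2^2\leq C\int f|s|^2$. Here $f$ is the norm of the self-dual curvature of $E\otimes T_\pm$.

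The Cwikel--Lieb--Rozenblum inequality gives $l\leq C\int(f^2+f^{3/2})\leq c(L)$. We recall Rumin's proof \cite{rum}, to show that the constant does not depend on $A$. Take an $\dot H^1$-orthonormal basis $s_i$ and put $\varrho=\sum|s_i|^2$. By domination, the heat kernel of $\nabla^*\nabla$ at time $u$ is at most $C(u^{-2}+u^{-3/2})$. So the spectral projection $P_\lambda$ onto $[0,\lambda]$ satisfies $\sum|P_\lambda s_i|^2\leq C(\lambda+\lambda^{1/2})$ pointwise. Therefore
\[l=\int_0^\infty\sum_i\|(1-P_\lambda)s_i\|_2^2\,\dd\lambda\geq C^{-1}\int\min(\varrho^2,\varrho^3).\]
Combine this with $l\leq C\int f\varrho$ and Young's inequality. \done

\section{The index of the penalized Yang--Mills functional}\label{s3}

Fix $A_0$, a level $L>0$ and $\tau\in(0,1]$. Let $\eps>0$ be small and $t\in[1,2]$. In this Section, constants $C$ may depend on $A_0$, $L$ and $\tau$, but not on $\eps$ or $t$. Put
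\[w=r^{-4},\qquad p=\eps\,(2-r^{-1}-r^{-3/2})+\frac{\eps^{15}r}{1+\eps^{30}r},\qquad g=\eps r^{-2}+\eps^{15},\]
and write $\|f\|_\cK^2=\la f,\cK f\ra$. We consider $\Phi=Y+t\Psi$, where
\begin{align*}
Y&=\int r^{3/2}|F^+|^2+\tau|F^+|^6,\\
\Psi&=\int p\,|F^-|^2+\eps^{15}\int r^2\big(|F^+|^2+|F^+|^6\big)+\frac\eps2\|we\|_\cK^2+\frac{\eps^{16}}2\|e\|_\cK^2 .
\end{align*}
The potential $p$ is a Newtonian attraction plus a much weaker confinement. The last two terms are Coulomb energies; they prevent bubbling. Note that $\Psi\geq0$, and that $\Psi\to0$ as $\eps\to0$ on any connection in $A_0+C_c^\infty$.

Call a connection {\it tame} if it is the limit, weakly in $L^6_{1,loc}$ on all of $M$ and after gauge transformations, of a sequence in $\cA$ with $\Phi\leq L$.

\begin{lemma}\label{tame}
Every sequence in $\cA$ with $\Phi\leq L$ has a subsequence with a tame limit. If $\eps$ is small, a tame connection satisfies the hypotheses of Lemma \ref{abel} with $C_0$ independent of $\eps$, the conclusion of Lemma \ref{count}, and $\dim K_A\geq4N$.
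\end{lemma}

\pf The energy is bounded because the charge is fixed. Since $\cK|F^+|^2$ is bounded, the bound on $\|e\|_\cK$ gives $(\int_{B_R(x)}|F^-|^2)^2\log(1/R)\leq C\eps^{-16}$ for small $R$. So no energy concentrates, and $F$ is bounded in $L^6$ on unit balls, by a constant depending on $\eps$. Thus Lemma \ref{comp} applies with empty exceptional set. The hypotheses of Lemma \ref{abel} and the conclusion of Lemma \ref{count} pass to the limit.

Let $a_n\in K_{A_n}$ have unit $L^2_1$ norm, and suppose $a_n\to0$ weakly. Then $a_n\to0$ locally uniformly. The energy in $\{r\geq\eps^{-30}\}$ is $O(\eps^{15})$. So (\ref{zero}) and (\ref{weitz}) give
\[1\leq C\int|F||a_n|^2\leq o(1)+C\eps^{15/2},\]
which is impossible. Hence $4N$ orthonormal elements of $K_{A_n}$ have linearly independent limits in $K_A$. \done

We compute the variations of $\Phi$ at a tame connection, in compactly supported directions $b$. Write $|F^-|^2=e+|F^+|^2$ in the first term of $\Psi$. The terms of $\Phi$ that involve only $F^+$ then form an integral $\int h(x,F^+)$, with $h$ strictly convex in $F^+$. Put
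\[\psi=\frac{\partial h}{\partial F^+},\qquad u=t\big(p+\eps w\cK(we)+\eps^{16}\cK e\big),\qquad\Pi(x)=1+\int_{B(x)}\frac{|F|^2(y)}{d(x,y)}\,\dd y.\]
Then $|F^+|\leq|\psi|$ and $h\leq|\psi||F^+|\leq6h$. Also
\begin{equation}\label{u}
|\nabla u-t\nabla p|\leq C(\eps r^{-4}+\eps^{16})\Pi,\qquad|\nabla u|\leq Cg\Pi,\qquad\|\Pi b\|_2\leq C\|b\|_{L^2_1}.
\end{equation}
The last bound follows from $\Pi^2\leq C+C\int_{B(x)}d^{-2}|F|^2$ and the local Hardy inequality.

Along $A+sb$ the form $e\,{\rm vol}$ changes by $-\dd\big(2s\la b\wedge F\ra+s^2\la b\wedge\dd_Ab\ra+O(s^3)\big)$. Hence
\begin{align}
\dd\Phi(b)&=\int\la\psi,\dd_Ab\ra+2\la\dd u\wedge b,*F\ra,\label{first}\\
\Hess(b)&=\int h''(\dd_A^+b,\dd_A^+b)+\la\psi,[b\wedge b]\ra+2\la\dd u\wedge b,*\dd_Ab\ra\nonumber\\
&\qquad+t\eps\|w\dot e\|_\cK^2+t\eps^{16}\|\dot e\|_\cK^2.\label{second}
\end{align}
Here $\dot e=-2\dd^*(v^-_b-v^+_b)$, where $v_b^\pm(X)=\la b,i_XF^\pm\ra$.

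A tame connection is {\it critical} if (\ref{first}) vanishes, that is, $\dd_A^*\psi=2i_{\nabla u}(F^--F^+)$. Its {\it index} is the maximal dimension of a space of compactly supported forms on which (\ref{second}) is negative definite.

Let ${\cal R}=(1+\nabla^*\nabla)^{-1}$ on real 1-forms. Since $M$ is Ricci flat, $|{\cal R}(x,y)|\leq G_1(x,y)$. For a form $a$ write $v=v_a^-$ and put
\[s_a(x,y)=G_1(x,y)\big(|a|^2(x)|F^-|^2(y)+|a|^2(y)|F^-|^2(x)\big)-4\la v(x),{\cal R}(x,y)v(y)\ra.\]
Since $|i_XF^-|^2=\frac12|X|^2|F^-|^2$, we have $2|v|^2\leq|a|^2|F^-|^2$. Therefore $s_a\geq0$.

On flat $\R^4$ or $\R^3\times S^1$ we can say more. Decompose $a=i_XF^-+a^\perp$ orthogonally at each point. Then $s_a/G_1$ equals
\begin{equation}\label{flat}
\tfrac12|F^-|^2(x)|F^-|^2(y)|X(x)-X(y)|^2+|a^\perp|^2(x)|F^-|^2(y)+|a^\perp|^2(y)|F^-|^2(x).
\end{equation}
So if $F^-\neq0$, then $s_a\equiv0$ only for the {\it translation modes} $a=i_XF^-$ with $X$ constant.

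Put $S_1(a)=\iint s_a$ and $S_w(a)=\iint w(x)w(y)s_a$, and define
\[\nn{a}^2=\|wa\|^2_{L^2_1}+\|r^{-7/4}a\|_2^2+\eps^{15}\|a\|^2_{L^2_1}.\]

\begin{lemma}\label{trace}
Let $A$ be tame and $a\in K_A$. As $\eps\to0$,
\begin{align*}
\frac1{t\eps}\sum_{j=0}^3\Hess(I_ja)\leq&-S_w(a)-\eps^{15}S_1(a)-C^{-1}\|r^{-7/4}a\|_2^2\\
&+C\|r^{-2}a\|_2^{1/2}\nn{a}^{3/2}+o(1)\nn a^2.
\end{align*}
\end{lemma}

\pf The first term of (\ref{second}) vanishes on $K_A$. On $\Lambda^+$ the $I_j$ induce the identity and three half-turns, whose sum is zero. So $\sum_j[I_ja\wedge I_ja]^+=0$, and the second term drops out.

For $b=I_ja$ we have $*\dd_Ab=-\dd_Ab$ and $\dd_A^*b=0$. Moreover $\sum_j\la I_ja\otimes I_ja\ra$ is $|a|^2$ times the metric. Therefore
\[\sum_j\la\dd u\wedge I_ja,\dd_AI_ja\ra=\la\dd u,\,2\dd|a|^2-\dd|a|^2\ra,\]
and the third term contributes $-2\int(\Delta u)|a|^2$. (For $u=|x|^2$ on $\R^4$ this is the computation behind the hyper-K\"ahler potential of \cite{mac}.)

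The form $F^-$ commutes with the $I_j$, so $v^-_{I_ja}=I_jv$. The untwisted operator $D$ satisfies $DD^*=\Delta$ and $D^*D=\nabla^*\nabla$, and $\Delta\cK=G_1$. Hence for every 1-form $y$
\begin{equation}\label{DKD}
\sum_j\|\dd^*I_jy\|_\cK^2=\la Dy,\cK Dy\ra\leq\la y,{\cal R}y\ra\leq C\|y\|_{4/3}^2.
\end{equation}

Consider the term $\frac12\|e\|_\cK^2$ of $\Psi$. Its part involving only $F^-$ contributes at most $-2\int|a|^2G_1|F^-|^2+4\la v,{\cal R}v\ra=-S_1(a)$. By (\ref{DKD}) the rest is at most
\[2\int|a|^2G_1|F^+|^2+C\|a\|_4\,\big\||a||F^+|\big\|_{4/3}.\]
The bound $Y\leq L$ shows that $F^+$ tends to zero at infinity in $L^4\cap L^5$, uniformly. So for each $\eta>0$ the rest is at most $\eta\|a\|^2_{L^2_1}+C_\eta\|r^{-7/4}a\|_2^2$. After multiplication by $\eps^{15}$ this is $o(1)\nn a^2$.

For $\frac12\|we\|_\cK^2$, apply the same computation with $wv$ in place of $v$. The main term is $-S_w(a)$. The other terms contain $F^+$ or a derivative of $w$, and $|\nabla w|+|\Delta w|\leq Cw$. Those coming from $\Delta u$ are at most $C\int(w+w^2\Pi)|a|^2$. The remaining ones are controlled by (\ref{DKD}) and
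\[\big\||\dd w||a||F|\big\|_\cK^2\leq C\int\Pi w^2|a|^2\leq C\|wa\|_2\|wa\|_{L^2_1}.\]
All of them are at most $C\|r^{-2}a\|_2^{1/2}\nn a^{3/2}$.

Finally, outside a fixed compact set, $\Delta p\geq C^{-1}\eps r^{-7/2}-C\eps^{15}/r$. On that set $|\Delta p|\leq C\eps$. Young's inequality gives $\eps^{14}/r=o(1)(r^{-7/2}+\eps^{15})$, which completes the proof. \done

Next we estimate the multiplier $\psi$.

\begin{lemma}\label{psi}
Let $A$ be critical, and let $\varphi\geq0$ be supported in $B(x)$. Then
\begin{align}
\int|\psi|\varphi&\leq C[\varphi],\label{p1}\\
\int|\psi|\varphi&\leq C[\varphi]\Big(g(x)+\int e^{-d(x,\cdot)/2}|\psi|(1+|F^+|)\Big),\label{p2}\\
\int|\psi||F^+|&\leq C\eps+C[F^+]\int|\psi||F^+|.\label{p3}
\end{align}
\end{lemma}

\pf We may assume $\varphi$ bounded, or else $\varphi=|F^+|$. For $i=0,1$ solve $(i+\nabla^*\nabla)\xi=\varphi\psi/|\psi|$. Kato's inequality gives $|\xi|\leq G_i\varphi$. The formula for $(i+\Delta)|\xi|^2$ gives
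\begin{equation}\label{kato}
G_i|\nabla\xi|^2\leq[\varphi]\,G_i\varphi.
\end{equation}
We test (\ref{first}) with $b=2\dd_A^*\xi$. Cutting $b$ off at infinity causes no error in the limit, because $b\in L^2\cap L^6$ and $\psi/r\in L^2+L^{6/5}$. By (\ref{weitz}) and (\ref{u}),
\[\int|\psi|\varphi\leq C\|g\Pi\nabla\xi\|_2+C\int|\psi|(i+|F^+|)\,G_i\varphi.\]

For $i=0$, (\ref{kato}) gives $\|g\Pi\nabla\xi\|_2\leq C\eps[\varphi]+C\eps^{15}\|\nabla\xi\|_2$. If $\varphi$ is supported in a unit ball, then $\|\nabla\xi\|_2\leq C[\varphi]$, and we get (\ref{p1}). If $\varphi=|F^+|$, then $\|\nabla\xi\|_2\leq C\|rF^+\|_2\leq C\eps^{-15/2}$, and we get (\ref{p3}).

For $i=1$ we have $G_1\varphi\leq C[\varphi]e^{-d(x,\cdot)/2}$. So (\ref{kato}) gives $\int_{B(y)}\Pi^2|\nabla\xi|^2\leq C[\varphi]^2e^{-d(x,y)/2}$. Summing over a cover by unit balls gives (\ref{p2}). \done

In particular $m(x):=\|\psi\|_{L^{3/2}(B(x))}$ is uniformly bounded, and $\int|\psi||b|^2\leq C\|b\|^2_{L^2_1}$.

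From now on we consider a sequence $\eps=\eps_n\to0$ with critical connections $A_n$. We often omit $n$, and we pass to subsequences freely.

Suppose $r(x_n)\to\infty$. Then $(M,x_n)$ converges to $\R^3\times S^1$. By Lemma \ref{comp}, $A_n$ converges near $x_n$ to a finite energy instanton $B$. Its holonomy at infinity is $\exp(2\pi\mu\sigma)$, by the $L^6$ bound on ${\rm tr}\,W$. Lift $x_n$ to $\Omega$, let $\nu\in\R^3$ be the limit of its radial direction, and put $\omega_\nu=\sum\nu_j\omega_j$.

The next lemma says that far out $\psi$ is a single Coulomb field.

\begin{lemma}\label{far}
There are real numbers $\kappa_n$ such that, with
\[\rho=(\eps+|\kappa_n|)r^{-2}+r^{-9/4}+\eps^{15},\]
we have $m\leq C\rho$. If $r(x_n)\to\infty$, then $\psi/\rho(x_n)$ converges near $x_n$ to a smooth bounded form $\psi_B$, with
\[\dd_B^*\psi_B=\gamma\,i_\nu F_B,\qquad\psi_B-\kappa\,\omega_\nu\otimes\sigma\to0\mbox{ at infinity}.\]
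Here $\gamma=\lim2t|\nabla p|/\rho$, and $\kappa$ is a fixed positive multiple of $\lim\kappa_n/(r^2\rho)$. Both limits are taken at $x_n$.
\end{lemma}

\pf Write $\psi=\sum\omega_j\otimes\psi_j$. Let $X$ be the vector field on $\R^3$ with components $X_j=\oint\la\psi_j,\sigma\ra\theta$, extended by zero. For a function $f$ and a vector field $\beta$ on $\R^3$ put
\[\Lambda(f,\beta)=\int X\cdot(\nabla f+{\rm curl}\,\beta).\]
Let $\zeta_R$ be a radial cut-off equal to $1$ for $|y|\leq R$ and to $0$ for $|y|\geq2R$. Put $\kappa(R)=-\Lambda(\zeta_R,0)/4\pi$ and $\kappa_n=\kappa(\eps^{-2})$. The number $\Theta=1+\sup m/\rho$ is finite for each $n$.

By (\ref{p2}), $\|\psi\|_{L^{5/3}(B(x))}\leq C\Theta\rho(x)$. On the cells meeting the support of $\sigma$, the same bound holds in $L^2$, by Lemma \ref{abel}(ii) and elliptic regularity. Testing (\ref{first}) with $\sigma\otimes(f\theta+\beta\cdot\dd x)$ therefore gives
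\begin{equation}\label{lam}
|\Lambda(f,\beta)|\leq C\Theta\sum_Q\rho_Q\Big(h_Q\sup_Q|(f,\beta)|+r_Q^{-1}\sup_Q|\nabla(f,\beta)|\Big).
\end{equation}
Consider a pair supported in $R\leq|y|\leq4R$, of size $O(1)$ and gradient $O(1/R)$. By the Cauchy--Schwarz inequality, (\ref{lam}) is at most $C\Theta R^{3/2}\rho(R)$ for it. This bounds $\kappa(2R)-\kappa(R)$. It also bounds $\Lambda(0,\zeta_R{\bf e})$ for a constant unit vector ${\bf e}$, since this equals $-\Lambda(0,({\bf e}\cdot y)\nabla\zeta_R)$.

Let $R_-\leq R_+$ be the numbers $R$ and $\eps^{-2}$ in increasing order. Summing over dyadic radii between them gives
\[|\kappa(R)-\kappa_n|\leq C\Theta\big((\eps+|\kappa_n|)R_-^{-1/2}+R_-^{-3/4}+\eps^{15}R_+^{3/2}\big)=o(1)\,\Theta R^2\rho(R).\]
Here $o(1)$ refers to $R\to\infty$ and $\eps\to0$ jointly.

Let $\phi$ be a radial bump function of integral one, and let $x$ be far out. The Helmholtz decomposition $\phi(y-x){\bf e}=\nabla f+{\rm curl}\,\beta$ has $|(f,\beta)|\leq C(1+|y-x|)^{-2}$, with one more power of decay for the gradient. Also $f(0)=-{\bf e}\cdot x/4\pi|x|^3$. This pair is admissible in (\ref{lam}), because $\psi/r\in L^2+L^{6/5}$.

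Take $R=|x|/10$ and subtract $\zeta_R\cdot(f,\beta)(0)$ from the pair. On $|y|\leq2R$ the remainder is $O(|y||x|^{-3})$, with gradient $O(|x|^{-3})$. Apply (\ref{lam}) to the remainder, and the previous estimates to the part subtracted. We obtain
\begin{equation}\label{coul}
\Big|(\phi*X)(x)-\kappa_n\frac x{|x|^3}\Big|\leq C\Theta\rho(x)\Big(\sum_Q\frac{h_Q}{(1+d(x,Q))^2}+o(1)\Big).
\end{equation}

Now let $r(x_n)\to\infty$, and divide $\psi$ by $\Theta\rho(x_n)$. Off the exceptional set of Lemma \ref{comp}, the Euler--Lagrange equation gives compactness in $L^{3/2}_{loc}$. The $L^{5/3}$ bound prevents concentration at that set. So there is a strong $L^{3/2}_{loc}$ limit $\psi_B$, bounded in $L^{3/2}$ on unit balls. By (\ref{u}) it satisfies $\dd_B^*\psi_B=\gamma\,i_\nu F_B$, where for the moment $\gamma$ and $\kappa$ are defined with $\Theta\rho$ in place of $\rho$.

The equation extends across the exceptional points, since cut-off functions around a point can have gradient small in $L^3$. As $D_B(i_\nu F_B)=0$, the components of $\psi_B$ are harmonic sections. They are therefore smooth and bounded.

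Translates of $(B,\psi_B)$ towards infinity subconverge to bounded harmonic sections of a flat bundle with non-central holonomy. Such sections are constant multiples of $\sigma$. We may assume that the $h_Q$ converge cell by cell near $x_n$. The limit is square summable, so the limit of the sum in (\ref{coul}) tends to zero at infinity. Thus (\ref{coul}) identifies the constants, and $\psi_B-\kappa\,\omega_\nu\otimes\sigma\to0$.

It remains to bound $\Theta$. Suppose $\Theta\to\infty$, and choose $x_n$ with $m(x_n)\geq\frac12\Theta\rho(x_n)$. Then $r(x_n)\to\infty$, since $m$ is bounded. The limit $\psi_B$ is non-zero, but $\kappa=0$. This contradicts the maximum principle for $|\psi_B|$. \done

We may assume that the $\kappa_n$ are all non-negative or all non-positive.

\begin{lemma}\label{type}
There is a sign $\varsigma=\pm$, depending only on the sequence $A_n$, with the following property. Suppose $\eps^4r(x_n)\to\infty$ and the limit $B$ at $x_n$ is not flat. Then the limit of $\partial^\varsigma_{A_n}$ has at least four linearly independent $L^2$ zero modes over $\R^3\times S^1$.
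\end{lemma}

\pf Since $B$ is not flat, $p(x_n)$ is bounded. So $\eps^{30}r(x_n)\to0$, and $|\nabla p|$ is comparable to $g$ at $x_n$. Also $r^{-9/4}=o(\eps r^{-2})$ there. Hence $\gamma$ and $\kappa$ are not both zero.

By the maximum principle, $\psi_B=\omega_\nu\otimes\xi$ with $\xi-\kappa\sigma\to0$. Since $F_B$ commutes with $I_\nu$, the equation for $\psi_B$ becomes
\[\dd_B\xi=\pm\gamma\,i_{\partial_\theta}F_B,\]
with a universal sign. The instanton $B$ is irreducible, because flat $\R^3\times S^1$ has no $L^2$ harmonic forms. So $\gamma=0$ would force $\xi=0$ and $\kappa=0$. If $\kappa=0$, then $\xi=0$, so $i_{\partial_\theta}F_B=0$ and $B$ is flat. Thus $\gamma>0$ and $\kappa\neq0$.

The equation says that the horizontal lift of $\partial_\theta$, corrected by $\pm\xi/\gamma$, preserves $B$. Its flow at time $2\pi$ is an automorphism of $B$, hence equals some $\delta=\pm1$. So $B$ is the pull-back of a finite energy monopole on $\R^3$, tensored with the flat line bundle of holonomy $\delta$. We have $W=\delta\exp(2\pi\Xi)$, where the Higgs field $\Xi$ is $\xi/\gamma$ times a universal sign. At infinity $\Xi$ tends to $\varsigma v\sigma$ with $v>0$. The sign $\varsigma$ is determined by that of the $\kappa_n$, so it does not depend on $x_n$.

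The monopole has positive charge \cite{jaf-tau}. By Callias' theorem \cite{cal}, its Dirac operator with Higgs field shifted by ${\bf i}s$ has a non-zero $L^2$ kernel whenever $|s|<v$. This kernel gives a harmonic spinor for $B$ twisted by the flat line bundle of holonomy $\delta e^{\pm2\pi{\bf i}s}$.

Now use $\exp(2\pi\mu\sigma)=\delta\exp(2\pi\varsigma v\sigma)$.
\begin{itemize}
\item If $\varsigma=+$, then $v=\mu+j/2$ with $j\geq0$ and $\delta=(-1)^j$. Take $s=j/2$.
\item If $\varsigma=-$, then $v=j/2-\mu$ with $j\geq1$ and $\delta=(-1)^j$. Take $s=(j-1)/2$.
\end{itemize}
In both cases $|s|<v$, and the twisting holonomy is $\varsigma1$. The limit of $T_\varsigma$ consists of four copies of this line bundle. \done

We can now prove the main result of this Section.

\begin{theorem}\label{index}
There is a constant $c(L)$, depending only on $M$ and $L$, with the following property. Let $q<k-c(L)$ and $\tau,\delta>0$. If $\eps$ is small, then every critical connection with $Y\geq\delta$ has index greater than $q$.
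\end{theorem}

\pf Suppose that $\eps_n\to0$, and that $A_n$ is critical with $Y\geq\delta$ and index at most $q$. We show that $q\geq k-c(L)$.

\vspace{0.05in}\noindent{\it Step 1: a large space of stable zero modes.} Complete the compactly supported forms in the norm
\[\|b\|_n^2=\|b\|^2_{L^2_1}+\int h''(\dd_A^+b,\dd_A^+b).\]
The completion contains $K_A$: cutting off $a\in K_A$ at radius $R$ produces $\dd_A^+$ of size $|a|/R$, while the weights in $h$ are $O(r^2)$. By (\ref{u}), (\ref{DKD}) and (\ref{p1}), the Hessian is bounded in this norm, uniformly in $n$.

Its negative spectral subspace has dimension at most $q$. Let $V_n$ consist of those $a\in K_A$ for which all four $I_ja$ are orthogonal to this subspace. Then $\dim V_n\geq4N-4q$. For $a\in V_n$ each $\Hess(I_ja)$ is non-negative. So Lemma \ref{trace} gives
\begin{equation}\label{stab}
S_w(a)+\eps^{15}S_1(a)+C^{-1}\|r^{-7/4}a\|_2^2\leq C\|r^{-2}a\|_2^{1/2}\nn a^{3/2}+o(1)\nn a^2.
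\end{equation}
It also gives $\Hess(I_ja)\leq C\eps\nn a^2$. By the spectral theorem,
\begin{equation}\label{null}
|\Hess(I_ja,b)|^2\leq C\,\Hess(I_ja)\|b\|_n^2\leq C\eps\nn a^2\|b\|_n^2\qquad\mbox{for all }b.
\end{equation}

\noindent{\it Step 2: few of these modes survive in the limit.} Let $A_\infty$ be the limit of $A_n$ off a finite set $Z\subset M$. By (\ref{p1}) and the Euler--Lagrange equation, $\psi$ converges in $L^1_{loc}(M)$ to some $\psi_\infty$, and $\dd^*_{A_\infty}\psi_\infty=0$ off $Z$.

Suppose $\psi_\infty=0$. Then $F^+\to0$ in $L^1_{loc}$, and the bound $Y\leq L$ gives $[F^+]\to0$. By (\ref{p3}), $Y\to0$, a contradiction. So $\psi_\infty\neq0$.

In the limit $\psi_\infty=(2r^{3/2}+6\tau|F^+|^4)F^+$, so $F^+_{A_\infty}$ is a smooth function of $\psi_\infty$. By elliptic bootstrapping both are smooth off $Z$, in suitable gauges. By (\ref{weitz}) and Aronszajn's unique continuation theorem, $\psi_\infty\neq0$ on a dense set.

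Let $a$ be a local weak limit of elements $a_n\in V_n$ with $\nn{a_n}\leq1$. Then $D_{A_\infty}a=0$. In (\ref{null}) take $b$ fixed and compactly supported in $M\setminus Z$. The last three terms of (\ref{second}) contribute $O(\eps)$. Hence $\int\la\psi_\infty,[I_ja\wedge b]\ra=0$ for all such $b$. This means
\[\sum_{i=1}^3I_iI_j[\psi_{\infty,i},a]=0,\qquad j=0,1,2,3.\]
These four equations force $[\psi_{\infty,i},a]=0$ for each $i$. Centralizers of non-zero elements of $\mathfrak{su}(2)$ are one dimensional, so $[a\wedge a]=0$. By (\ref{weitz}), $|a|^2$ is subharmonic off $Z$. It is subharmonic across $Z$ too, because $a\in L^4_{loc}$. Since $r^{-7/4}a\in L^2$, the mean value inequality gives $|a|=O(r^{1/4})$.

A theorem of Li \cite{li} bounds the dimension of any linear space of sections with subharmonic norm squared and given polynomial growth, over a manifold with non-negative Ricci curvature. The bound depends only on the growth rate, the rank and the dimension. So any linear space of such limits has dimension at most an absolute constant $c_0$.

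\vspace{0.05in}\noindent{\it Step 3: counting bubbles and clusters.} A {\it zoom} is a sequence of points $x_n$ and scales $\lambda_n$ such that either $\lambda_n\to0$, or $\lambda_n=1$ and $\eps^4r(x_n)\to\infty$. After rescaling by $\lambda_n^{-1}$, the $A_n$ subconverge to an instanton on $\R^4$ or on $\R^3\times S^1$. Call the zoom {\it essential} if this instanton is not flat. Call two zooms {\it separated} if $\lambda_n/\lambda_n'+\lambda_n'/\lambda_n+d(x_n,x_n')/\lambda_n\to\infty$.

Each essential zoom carries four independent $L^2$ zero modes for the limit of $\partial^\varsigma_{A_n}$. On $\R^4$ this follows from the index theorem on $S^4$. On $\R^3\times S^1$ it is Lemma \ref{type}. Cut these modes off at infinity, near the exceptional points and near the positions of smaller zooms. The errors can be made arbitrarily small in $\|\cdot\|_*$, relative to the $L^2$ norm. For separated zooms the transplanted spinors have disjoint supports. So by Lemmas \ref{count} and \ref{tame}, a separated family of $J$ essential zooms satisfies
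\begin{equation}\label{J}
J\leq n_\varsigma+c(L).
\end{equation}
Choose a subsequence and a separated family for which $J$ is maximal. Along any further subsequence, an essential zoom then subconverges to a bounded distance, in position and scale, from a member of the family.

For each member, with limit $B$, fix a bump function $\phi\geq0$ supported off the exceptional set, with $\int\phi|F_B|^2>0$. Impose on $a\in V_n$ the four linear conditions $\int\phi\,v_a^-=0$, in the rescaled coordinates. This defines $V_n'\subset V_n$, with $\dim V_n'\geq4N-4q-4J$. In the limit these conditions exclude every non-zero translation mode of $B$, since $v^-=\frac12|F_B|^2X$ for such a mode.

\vspace{0.05in}\noindent{\it Step 4: no other modes are lost.} We claim that $\dim V_n'\leq c_0$ for large $n$. Otherwise, take local weak limits of $\nn\cdot$-orthonormal bases. By Step 2 we find $a_n\in V'_n$ with $\nn{a_n}=1$ whose limit is zero. Then $\|r^{-2}a_n\|_2\to0$, and (\ref{stab}) gives
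\[S_w(a_n)\to0,\qquad\eps^{15}S_1(a_n)\to0,\qquad\|r^{-7/4}a_n\|_2\to0.\]
So $\|b_n\|_{L^2_1}$ is bounded away from zero, either for $b_n=wa_n$ or for $b_n=\eps^{15/2}a_n$. In the first case $\|b_n\|_2\to0$ and $|D_Ab_n|\leq C|b_n|$. In the second case (\ref{zero}) applies. In both cases (\ref{weitz}) shows that $\|b_n\|_4$ is bounded away from zero. Since $b_n$ is bounded in $L^2_1$, the same holds on some unit ball.

Apply the refined Sobolev inequality \cite{led}
\[\|f\|_4^2\leq C\|\dd f\|_2\,\sup_{x,\lambda}\lambda^{-3}\int_{B_\lambda(x)}|f|\]
to a cut-off of $|b_n|$. We find points $x_n$ and scales $\lambda_n\leq1$ along which $b_n$, rescaled as a 1-form, has a non-zero weak limit.

Suppose $\lambda_n$ does not tend to zero. Then we may take $\lambda_n=1$, and we are in the second case. From $\eps^{-15/2}\|r^{-7/4}b_n\|_2\to0$ we get $\eps^{30/7}r(x_n)\to\infty$. So $(x_n,\lambda_n)$ is a zoom in every case.

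The limit $b$ satisfies $D_Bb=0$, $b\in L^4$ and $\nabla b\in L^2$. If $B$ were flat, (\ref{weitz}) would give $b=0$. So the zoom is essential, and we may assume it belongs to our family. The rescaled kernels $G_1$ and ${\cal R}$ converge to their flat models, and $w/w(x_n)\to1$ along a zoom. Fatou's lemma gives $s_b\equiv0$. By (\ref{flat}), $b$ is a translation mode. The conditions of Step 3 now force $b=0$. This contradiction proves the claim.

Thus $4N-4q-4J\leq c_0$. Together with (\ref{J}) this gives $q\geq k-c(L)$. \done

\section{The moduli space}\label{s4}

Let ${\cal G}$ be the group of gauge transformations $\gamma$ with $(\gamma-1)/r\in L^2$ and $\nabla_{A_0}\gamma\in\cT$. Its elements tend to the identity at infinity, so it acts freely on $\cA$. Put
\[\cB=\cA/{\cal G},\qquad\cM=\cN/{\cal G}.\]
The linear estimates of the Appendix show that $\nabla_A^*\nabla_A$ is invertible on the Lie algebra of ${\cal G}$. This gives slices in the usual way, so $\cA\to\cB$ is a principal bundle. The same estimates and (\ref{weitz}) show that the framed moduli space $\cM$ is a smooth manifold.

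Let $M^+$ be the one-point compactification of $M$. Cutting off at infinity shows that ${\cal G}$ is weakly equivalent to the group of based maps $M^+\to{\rm SU}(2)$. Hence $\cB$ is weakly equivalent to a component of ${\rm Map}_*(M^+,B{\rm SU}(2))$.

Put $\cA(L)=\{A\in\cA:\int r^{3/2}|F^+|^2<L\}$. A {\it filling} of a map $S^{i-1}\to\cA$ is an extension to the disc $D^i$. For $i=0$ a filling is just a point.

\begin{lemma}\label{minmax}
Let $0\leq i\leq q<k-c(L)$ and $0<\delta\leq L$. Suppose a map $S^{i-1}\to\cA$ has a filling in $\cA(L)$. If its image lies in $\cA(\delta)$, it has a filling in $\cA(\delta)$. If its image lies in $\cN$, it has a filling in $\cN$.
\end{lemma}

\pf Choose $\tau$ so small that $Y<L$ on the given filling and $Y<\delta$ on its boundary. We first approximate the filling by one in $A_0+C_c^\infty$, with supports in a fixed compact set. Let $y_0$ be the infimum of $\max Y$ over all such fillings of the new boundary. We claim that $y_0$ equals the maximum of $Y$ on the boundary (taken to be $0$ if $i=0$).

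Suppose that $y_0$ is larger. Let $y(t)$ be the corresponding min-max value of $Y+t\Psi$. It is non-decreasing in $t$ and at least $y_0$. Also $y(2)\to y_0$ as $\eps\to0$. For small $\eps$ we have $y(2)<L$, and $\Phi<y_0$ on the boundary.

We use Struwe's monotonicity argument \cite{str}. Choose $t\in[1,2)$ at which $y$ is differentiable with $y'(t)\leq2(y(2)-y(1))+\eps$. For $t'>t$ close to $t$, take a filling with $Y+t'\Psi\leq y(t')+(t'-t)^2$. On it $\max\Phi\leq y(t)+o(1)$ as $t'\to t$. Wherever $\Phi\geq y(t)$ we have $\Psi\leq y'(t)+o(1)$, and so $Y\geq y_0/2$ if $\eps$ is small.

No filling has $\Phi<y(t)$ everywhere. By Lemma \ref{descent} there are therefore connections $A_n$, with $\Phi(A_n)\to y(t)$ and $Y(A_n)\geq y_0/2$, which are not $\frac1n$-unstable. The first three derivatives of $\Phi$ are bounded near $A_n$ in the norms $\|\cdot\|_{A_n}$ of the Appendix. Hence $\dd\Phi_{A_n}\to0$. For the same reason, the Hessians at $A_n$ cannot be uniformly negative on $(q+1)$-dimensional spaces.

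Let $A$ be a tame limit, and let $\zeta\geq0$ be a compactly supported cut-off. The forms $\zeta(A_n-A)$ are bounded in $L^6_1$ and tend to zero uniformly. Testing $\dd\Phi_{A_n}$ with them gives $\int\zeta\la\psi_{A_n}-\psi_A,F^+_{A_n}-F^+_A\ra\to0$. By convexity, $F^+_{A_n}\to F^+_A$ in $L^6_{loc}$. The weight $r^2$ in $\Psi$ makes the tails of $Y$ uniformly small, so $Y(A)\geq y_0/2$.

The densities $e$ converge weakly in $L^3_{loc}$ and are bounded in $L^1$, and the kernel $\cK$ decays. So $u$ converges in $C^1_{loc}$. Consequently (\ref{first}) and (\ref{second}) converge for each compactly supported $b$. Thus $A$ is critical, of index at most $q$. This contradicts Theorem \ref{index} and proves the claim.

The first assertion follows. If the boundary lies in $\cN$, we take the approximation arbitrarily close, with $\tau$ fixed. This gives fillings on which $Y$, and hence $[F^+]$, is arbitrarily small. Now apply the retraction of Lemma \ref{retract}. \done

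It remains to remove the bound $L$. Let $\vartheta=\gamma^{-1}\dd\gamma$ for an isometry $\gamma:S^3\to{\rm SU}(2)$. On $\R^4\setminus0$, with $s=\log|x|$, consider connections $f(s)\vartheta$. For a suitable choice of $\gamma$,
\[\|F^+\|_2^2=\frac34\int\big(f'+2f(1-f)\big)^2\dd s.\]
The decreasing profile $(1+e^{2s})^{-1}$ is the basic instanton. Its mirror image has $\|F^+\|_2^2=1$. Let $f_+$ be a smooth truncation of the instanton profile, equal to $1$ near $-\infty$ and to $0$ near $+\infty$, with $\|F^+\|_2$ small.

A compact family of connections can be cut off to be trivial on a tiny ball about $o$. This changes $F$ arbitrarily little in $L^2$, along a linear homotopy. We can then insert any profile which vanishes near $+\infty$, translated so far to the left that the metric is as nearly Euclidean as we like. Inserting $f_+$ is the grafting operation of Section \ref{s2}. Let $\cA_j$ be the configuration space obtained from $\cA$ by grafting $j$ times. Its effective charge is $k+j$.

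\begin{lemma}\label{pair}
Let $0\leq i\leq q<k-c(2)$. Then every map $S^{i-1}\to\cA(\frac12)$ has a filling in $\cA(\frac12)$.
\end{lemma}

\pf The map has a filling in $\cA(L)$ for some $L$, since $\cA$ is affine. Fix this $L$. We prove the following by {\it downward} induction on $j\geq0$: a map $S^{i-1}\to\cA_j(\frac12)$ with a filling in $\cA_j(L)$ has a filling in $\cA_j(\frac12)$. For $j>q-k+c(L)$ this is Lemma \ref{minmax}.

Assume the statement for $j+1$, and take a filling $\Gamma$ in $\cA_j(L)$ with boundary in $\cA_j(\frac12)$. We may assume that $\Gamma$ is trivial near $o$. Insert $f_+$. We get a filling in $\cA_{j+1}(L)$ with boundary in $\cA_{j+1}(\frac12)$. By induction this boundary has a filling in $\cA_{j+1}(\frac12)$.

Cut the new filling off near $o$, so that it equals $\vartheta$ on a much smaller ball. This does not change the boundary. In that ball insert the increasing profile $f_+(s_1-s)$, with $s_1$ very negative. We obtain a disc in $\cA_j(2)$.

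The boundary of this disc is $\Gamma|_{S^{i-1}}$ with the profile $\min(f_+(s),f_+(s_1-s))$ inserted. Increase $s_1$ until this profile vanishes. This is a homotopy in $\cA_j$. Along it the profile contributes at most the sum of the contributions of its two halves, which is close to $1$. So $\Gamma|_{S^{i-1}}$ has a filling in $\cA_j(2)$. Lemma \ref{minmax} with $L=2$ completes the induction. \done

We have arrived at the main theorem.

\begin{theorem}\label{main}
Let $M$ be an ALF gravitational instanton. There is a constant $c$, depending only on $M$, with the following property. Let $A_0$ be any model connection, of effective charge $k$, and let $0\leq q<k-c$ be an integer. Then the inclusion $\cM\subset\cB$ is $q$-connected. Thus the map
\[\cM\longrightarrow{\rm Map}_*(M^+,B{\rm SU}(2))_0\]
induces isomorphisms on homotopy and integral homology groups in degrees below $q$, and surjections in degree $q$.

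In particular $\cM$ is non-empty if $k>c$, and connected if $k>c+1$. If the asymptotics are fixed and the charge is raised by grafting, then $k$ equals the energy plus a constant.
\end{theorem}

\pf Take $c=c(2)$. Let $(D^i,S^{i-1})\to(\cB,\cM)$ be a map with $i\leq q$, and lift it to $(\cA,\cN)$. By Lemma \ref{pair} the boundary has a filling in $\cA(2)$. By Lemma \ref{minmax} it then has a filling in $\cN$. Any two fillings in the affine space $\cA$ are homotopic relative to the boundary. So the pair $(\cB,\cM)$ is $q$-connected. The statement on homology follows from the relative Hurewicz theorem. \done

\begin{remark}\rm
The rational homotopy groups of the mapping space are $H^{4-i}(M^+;\Q)\cong H_i(M;\Q)$. So $\pi_i(\cM)\otimes\Q\cong H_i(M;\Q)$ for $2\leq i<q$. In this range the moduli space recovers the second Betti number of the gravitational instanton. We have not computed $c$, and we do not claim that the range is optimal.
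\end{remark}

\section{Case studies}\label{s5}

\centerline{\sc The flat space $\R^3\times S^1$}
\vspace{0.1in}

\noindent Here $M^+\simeq S^4\vee S^3$. The indices $n_\pm$ are the numbers $k_0,k_1$ of constituent monopoles \cite{nye-sin}, and $N=k_0+k_1$ \cite{cha-hur,fos-ros}. So the framed caloron moduli space approximates $\Omega^3_0S^3\times\Omega^2S^3$ through dimension $\min(k_0,k_1)-c$.

The minimum cannot be replaced by the total energy. For $k_0=0$ one gets the monopole moduli space. Its fundamental group is $\Z$, while $\pi_1(\cB)=\Z_2\oplus\Z$. This is why Lemma \ref{type} has to distinguish the two types.

\vspace{0.2in}
\centerline{\sc The multi-Taub--NUT spaces}
\vspace{0.1in}

\noindent Let $M$ have $s\geq1$ centres. For each $\mu\in(0,\frac12)$ and each magnetic charge, the abelian asymptotic forms of \cite{cls} provide model connections. The manifold is simply connected, with $b_2=s-1$. So in the range of Theorem \ref{main}, $H^*(\cM;\Q)$ is a polynomial algebra on $s-1$ generators of degree two. For $s=1$ we have $M^+=S^4$, and the limiting space is $\Omega_0^3S^3$, as for instantons on $\R^4$.

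For $s\geq3$ we may take $A_0$ flat on the end, with holonomy ${\rm diag}(e^{2\pi{\bf i}j/s},e^{-2\pi{\bf i}j/s})\neq\pm1$. All instantons in $\cA$ then have $rF\in L^2$, so they decay rapidly in the sense of \cite{ete-jar}. Their energy is congruent to $\pm j^2/s$ modulo $\Z$. The corresponding moduli spaces, including those of fractional energy, are non-empty and connected for all sufficiently large energies.

\vspace{0.2in}
\centerline{\sc The dihedral spaces}
\vspace{0.1in}

\noindent These spaces have no tri-holomorphic circle action, and our proof does not need one. For $n=0$ or $n\geq4$, the end of the $D_n$ space has binary dihedral fundamental group, and the circle fibre is non-central in it. The defining representation in SU$(2)$ therefore gives a model connection which is flat on the end.

For $n\geq4$, the stable rational cohomology of $\cM$ is a polynomial algebra on $n$ generators of degree two. The Atiyah--Hitchin manifold ($n=0$) retracts onto $\R P^2$. Its moduli spaces have the rational cohomology of a point in the range of the theorem.

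\section{Appendix}\label{s6}

In this Appendix we prove the two lemmas used in Section \ref{s4}.

The first is a second order deformation lemma, in the spirit of Fang and Ghoussoub \cite{fan-gho}. It requires no compactness. For compactly supported $b$ put
\[\|b\|_A=\|rb\|_2+\|r\nabla_Ab\|_2+\|r\nabla_Ab\|_6.\]
These norms are gauge invariant and dominate $\|rb\|_\infty$. So $\|b\|_{A'}\leq(1+C\|A'-A\|_A)\|b\|_A$.

The functional $\Phi$ is a polynomial. Fix $\eps$ and a bound on $\Phi(A)$. Then H\"older's inequality bounds the first three derivatives of $\Phi$ on the ball $\|A'-A\|_A\leq1$. For the Coulomb terms one uses that $\cK$ maps $L^1\cap L^{3/2}$ to $L^\infty$.

Fix $q$ and a small $\delta>0$. Call $A$ {\it $\delta$-unstable} if one of the following holds on the whole ball $\|A'-A\|_A\leq\delta$:
\begin{itemize}
\item[(a)] $\dd\Phi_{A'}(b)\leq-\delta$, for a fixed $b\in C_c^\infty$ with $\|b\|_A\leq1$;
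\item[(b)] $\Hess_{A'}(\iota z)\leq-\delta|z|^2$, for a fixed linear map $\iota:\R^{q+1}\to C_c^\infty$ with $\|\iota z\|_A\leq|z|$.
\end{itemize}

\begin{lemma}\label{descent}
There is an $\eta=\eta(\delta,q)>0$ with the following property. Let $i\leq q$, and let $\Gamma:D^i\to A_0+C_c^\infty$ satisfy $\Phi<y+\eta$, with $\Phi<y$ on the boundary. Suppose that $\Gamma(x)$ is $\delta$-unstable whenever $\Phi(\Gamma(x))\geq y$. Then the boundary has a filling on which $\Phi<y$.
\end{lemma}

\pf Put $s=\delta/(4q+4)$ and $\eta=\delta s^2/4$. Let $D'$ be the compact set where $\Phi\circ\Gamma\geq y$. Cover it by finitely many tiny open sets $O$, with closures in the interior of the disc, each containing a point $x_O\in D'$. Since $i\leq q$, we can arrange that these sets form $q+1$ families, each consisting of disjoint sets. Choose cut-offs $0\leq\zeta_O\leq1$, supported in $O$, such that the interiors of the sets $\{\zeta_O=1\}$ cover $D'$.

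We treat the families in turn. On $O$ we add $s\zeta_Ob$ to the current map, where $b$ has norm at most one at $\Gamma(x_O)$. The total displacement over $O$ is then less than $\delta$, so (a) or (b) for $\Gamma(x_O)$ remains available.

In case (a) take the given $b$. In case (b) the map $x\mapsto\dd\Phi\circ\iota\in\R^{q+1}$ is continuous on a set of dimension at most $q$. So it has a nowhere vanishing $\eta'$-approximation $z(x)$, for any $\eta'>0$. Take $b=-\iota z/|z|$. Then $\dd\Phi(b)\leq\eta'$, and Taylor's formula applies.

In both cases $\Phi$ increases by at most $\eta'$, and it decreases by at least $2\eta-\eta'$ where $\zeta_O=1$. Away from the interiors of the sets $\{\zeta_O=1\}$, the original values of $\Phi$ are bounded away from $y$. So for small $\eta'$ the final map has $\Phi<y$. \done

The second lemma is a form of Taubes' correction argument \cite{tau1}.

\begin{lemma}\label{retract}
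For some $\delta_0>0$ there is a continuous retraction of $\{A\in\cA:[F^+]<\delta_0\}$ onto $\cN$.
\end{lemma}

\pf Let $\cY$ be the space of sections $\varphi$ with $r\varphi\in L^2$ and $\varphi\in L^6$. For $A\in\cA$ and $\varphi\in\cY$ solve $\nabla^*\nabla\xi=\varphi$ in $\dot H^1$, and put $b=\nabla_A\xi$. As in (\ref{kato}),
\[\|\xi\|_\infty\leq[\varphi],\qquad[|b|^2]\leq[\varphi]^2,\qquad\|b\|_2\leq C\|r\varphi\|_2.\]
We have $\dd_A^*b=\varphi$ and $\dd_Ab=[F,\xi]$. Write $F=F_{A_0}+F'$, where $F_{A_0}=O(r^{-2})$ and $F'\in\cY$. The Bochner formula with weight $r^2$, and local elliptic estimates, give
\begin{align*}
\|r\nabla b\|_2^2&\leq C\|r\varphi\|_2^2+C_A\big(\|\xi\|_\infty^2+\|r|b|^2\|_2\big),\\
\|\nabla b\|_6&\leq C\|\varphi\|_6+C_A\big(\|\xi\|_\infty+\|b\|_2\big).
\end{align*}
Only $C_A$ depends on $A$. Integration by parts gives
\[\|r|b|^2\|_2\leq C\|\xi\|_\infty\big(\|r\nabla b\|_2+\|b\|_2\big),\qquad\||b|^2\|_6\leq C\|\xi\|_\infty\|\nabla b\|_6.\]
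(One first uses the weights $\min(r,R)$ and then lets $R\to\infty$.) So $\varphi\mapsto b$ is bounded from $\cY$ to $\cT$. For $[\varphi]\leq1$ we also obtain
\begin{equation}\label{quad}
\|r|b|^2\|_2\leq C[\varphi]\|r\varphi\|_2+C_A,\qquad\||b|^2\|_6\leq C[\varphi]\|\varphi\|_6+C_A(1+\|r\varphi\|_2).
\end{equation}

Now let $\varphi$ be self-dual. By (\ref{weitz}), $A+2\dd_A^*\xi$ is an instanton exactly when
\[\varphi=-F^+-F^+\cdot\xi-2[\dd_A^*\xi\wedge\dd_A^*\xi]^+.\]
For small $\delta_0$, the right hand side is a contraction of the ball $[\varphi]\leq2\delta_0$ in the norm $[\,\cdot\,]$. By (\ref{quad}) the iterates starting at $0$ stay bounded in $\cY$. So there is a unique solution in that ball, and it lies in $\cY$. It vanishes if $A\in\cN$.

At the solution, the linearized equation on $\cY$ is the identity plus a compact operator. It is injective by the contraction property. The implicit function theorem therefore shows that the solution depends continuously on $A$. \done

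\begin{thebibliography}{99}

\bibitem{ati-jon} Atiyah, M.F., Jones, J.D.S.: {\it Topological aspects of Yang--Mills theory}, Commun. Math. Phys. {\bf 61} (1978).

\bibitem{bgr} Ballico, E., Gasparim, E., Rubilar, F.: {\it 25 open questions about vector bundles and their moduli}, arXiv:2106.06434.

\bibitem{bhmm} Boyer, C.P., Hurtubise, J.C., Mann, B.M., Milgram, R.J.: {\it The topology of instanton moduli spaces I: The Atiyah--Jones conjecture}, Ann. Math. {\bf 137} (1993).

\bibitem{cal} Callias, C.: {\it Axial anomalies and index theorems on open spaces}, Commun. Math. Phys. {\bf 62} (1978).

\bibitem{cha-hur} Charbonneau, B., Hurtubise, J.: {\it Calorons, Nahm's equations on $S^1$ and bundles over ${\mathbb P}^1\times{\mathbb P}^1$}, Commun. Math. Phys. {\bf 280} (2008).

\bibitem{che-che} Chen, G., Chen, X.: {\it Gravitational instantons with faster than quadratic curvature decay (II)}, J. Reine Angew. Math. {\bf 756} (2019).

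\bibitem{che} Cherkis, S.A.: {\it Instantons on gravitons}, Commun. Math. Phys. {\bf 306} (2011).

\bibitem{cls} Cherkis, S.A., Larra\'in-Hubach, A., Stern, M.: {\it Instantons on multi-Taub--NUT spaces I: Asymptotic form and index theorem}, J. Diff. Geom. {\bf 119} (2021), arXiv:1608.00018.

\bibitem{don-kro} Donaldson, S.K., Kronheimer, P.B.: {\it The geometry of four-manifolds}, Oxford University Press (1990).

\bibitem{ete-jar} Etesi, G., Jardim, M.: {\it Moduli spaces of self-dual connections over asymptotically locally flat gravitational instantons}, Commun. Math. Phys. {\bf 280} (2008), arXiv:math/0608597.

\bibitem{fan-gho} Fang, G., Ghoussoub, N.: {\it Morse-type information on Palais--Smale sequences obtained by min-max principles}, Comm. Pure Appl. Math. {\bf 47} (1994).

\bibitem{fos-ros} Foscolo, L., Ross, C.: {\it Calorons and constituent monopoles}, Commun. Math. Phys. {\bf 402} (2023).

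\bibitem{gas} Gasparim, E.: {\it The Atiyah--Jones conjecture for rational surfaces}, Adv. Math. {\bf 218} (2008).

\bibitem{gro-law} Gromov, M., Lawson, H.B.: {\it Positive scalar curvature and the Dirac operator on complete Riemannian manifolds}, Publ. Math. IH\'ES {\bf 58} (1983).

\bibitem{hur-mil} Hurtubise, J.C., Milgram, R.J.: {\it The Atiyah--Jones conjecture for ruled surfaces}, J. Reine Angew. Math. {\bf 466} (1995).

\bibitem{jaf-tau} Jaffe, A., Taubes, C.H.: {\it Vortices and monopoles}, Birkh\"auser (1980).

\bibitem{led} Ledoux, M.: {\it On improved Sobolev embedding theorems}, Math. Res. Lett. {\bf 10} (2003).

\bibitem{li} Li, P.: {\it Harmonic sections of polynomial growth}, Math. Res. Lett. {\bf 4} (1997).

\bibitem{li-yau} Li, P., Yau, S.-T.: {\it On the parabolic kernel of the Schr\"odinger operator}, Acta Math. {\bf 156} (1986).

\bibitem{mac} Maciocia, A.: {\it Metrics on the moduli spaces of instantons over Euclidean 4-space}, Commun. Math. Phys. {\bf 135} (1991).

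\bibitem{min} Minerbe, V.: {\it On the asymptotic geometry of gravitational instantons}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 43} (2010); {\it Rigidity for multi-Taub--NUT metrics}, J. Reine Angew. Math. {\bf 656} (2011).

\bibitem{nak-tak} Nakajima, H., Takayama, Y.: {\it Cherkis bow varieties and Coulomb branches of quiver gauge theories of affine type $A$}, Selecta Math. {\bf 23} (2017).

\bibitem{nye-sin} Nye, T.M.W., Singer, M.A.: {\it An $L^2$-index theorem for Dirac operators on $S^1\times\R^3$}, J. Funct. Anal. {\bf 177} (2000).

\bibitem{rum} Rumin, M.: {\it Balanced distribution-energy inequalities and related entropy bounds}, Duke Math. J. {\bf 160} (2011).

\bibitem{seg} Segal, G.: {\it The topology of spaces of rational functions}, Acta Math. {\bf 143} (1979).

\bibitem{str} Struwe, M.: {\it The existence of surfaces of constant mean curvature with free boundaries}, Acta Math. {\bf 160} (1988).

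\bibitem{tau1} Taubes, C.H.: {\it Self-dual Yang--Mills connections on non-self-dual 4-manifolds}, J. Diff. Geom. {\bf 17} (1982).

\bibitem{tau2} Taubes, C.H.: {\it Stability in Yang--Mills theories}, Commun. Math. Phys. {\bf 91} (1983).

\bibitem{tau3} Taubes, C.H.: {\it Min-max theory for the Yang--Mills--Higgs equations}, Commun. Math. Phys. {\bf 97} (1985).

\bibitem{tau4} Taubes, C.H.: {\it The stable topology of self-dual moduli spaces}, J. Diff. Geom. {\bf 29} (1989).

\bibitem{uhl} Uhlenbeck, K.K.: {\it Removable singularities in Yang--Mills fields} and {\it Connections with $L^p$ bounds on curvature}, Commun. Math. Phys. {\bf 83} (1982).

\end{thebibliography}

\end{document}
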